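\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
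\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\IsogPrimeDeg}{\textup{\textsf{IsogPrimeDeg}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title[Polynomial bounds for isogenies of prime degree]{Polynomial bounds for isogenies of prime degree over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field of degree $d$ and absolute discriminant $\Delta$. We show that a $k$-rational $p$-isogeny of elliptic curves is of Momose Type 3 as soon as $p$ exceeds both $\Delta^{3/2+\delta}$ and an effective constant depending only on $d$ and $\delta$. This bounds all isogeny primes for $k$ when $k$ contains no Hilbert class field of an imaginary quadratic field. The earlier general estimates were exponential in a power of $\Delta$. We also give a bound which is uniform in the degree, and a polynomial bound for abelian varieties of any dimension. The recently established zero-free half-plane for Hecke $L$-functions takes the place of the Generalised Riemann Hypothesis.
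\end{abstract}

\maketitle

\section{Introduction}

A prime $p$ is an \emph{isogeny prime} for a number field $k$ if some elliptic curve over $k$ has a $k$-rational isogeny of degree $p$. Following \cite{BD1}, we denote the set of these primes by $\IsogPrimeDeg(k)$. Mazur \cite{Mazur} proved that the largest isogeny prime for $\Q$ is $163$. For general $k$, Momose \cite{Momose} studied the \emph{isogeny character} $\lambda$, which gives the Galois action on the kernel, and showed that for large $p$ it has one of three Types. Type 3 is the one produced by complex multiplication defined over $k$, and it occurs only if $k$ contains the Hilbert class field of an imaginary quadratic field. Momose's classification was made effective by David \cite{David} and by Larson and Vaintrob \cite{LV}. Banwait and Derickx corrected it and turned it into an algorithm.

\begin{theorem}[Banwait and Derickx, Theorems 1.4 and 1.7 in \cite{BD1}]\label{thm:BD}
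Given $k$, one can compute a nonzero integer divisible by every isogeny prime whose character is not of Momose Type 1, 2 or 3. One can also compute a finite set $S_k$ which, under the Generalised Riemann Hypothesis (GRH), contains every isogeny prime whose character is not of Momose Type 3.
\end{theorem}

These works all evaluate $\lambda^{12}$ on a generator of a principal power of an auxiliary prime ideal. The resulting estimates for $p$ are exponential in the class number and regulator of $k$; see \cite[\S7]{LV}. By the Brauer--Siegel theorem they are therefore exponential in a power of the discriminant, already for quadratic fields. Our main result replaces them by a small power of the discriminant. Throughout, $k$ has degree $d \geq 2$, and $\Delta$ is the absolute value of its discriminant.

\begin{theorem}\label{thm:main}
Let $E/k$ be an elliptic curve with a $k$-rational $p$-isogeny whose character is not of Momose Type 3. Then we have the following.
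\begin{enumerate}
\item For every $\delta > 0$,
\[ p \leq \max\left\{p_0(d,\delta),\ \Delta^{3/2+\delta}\right\}, \]
where $p_0(d,\delta)$ is effectively computable. The exponent $3/2$ may be replaced by $1$ if $p \not\equiv 11 \pmod{12}$, or if $E$ is semistable at the primes above $p$.
\item There is an absolute, effectively computable constant $C$ such that
\[ p \leq d^{Cd^3}\Delta^{25}. \]
\end{enumerate}
In particular, if $k$ contains no Hilbert class field of an imaginary quadratic field, then these bounds hold for all of $\IsogPrimeDeg(k)$.
\end{theorem}

We do not assume GRH. We use instead the zero-free half-plane for Hecke $L$-functions, proved for all number fields in the preprints \cite{Axiom, Liu} following \cite{OpenAI}, and stated below as Theorem~\ref{thm:QRH}. That theorem is responsible for the removal of GRH from Theorem~\ref{thm:BD}. Our contribution is the size of the bound, which is new also under GRH.

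The proof uses very little about $E$. In Definition~\ref{def:loc_ell} we call a character \textbf{locally elliptic} if it satisfies the familiar conditions which an isogeny imposes on inertia and Frobenius elements. These are the conditions on which the algorithms of \cite[\S3 and \S7.2]{BD1} are based. We deduce Theorem~\ref{thm:main} from the following sharpening of Momose's classification, in which $\chi_p$ is the mod-$p$ cyclotomic character.

\begin{theorem}\label{thm:local}
Let $\lambda : G_k \to \F_p^\times$ be locally elliptic. Put $\gamma = 3/2$ if its signature is mixed, and $\gamma = 1$ otherwise. There are effective constants $p_0(d,\delta)$ and $C$ with the following property. If either
\begin{enumerate}
\item[(A)] $p > \max\{p_0(d,\delta), \Delta^{\gamma+\delta}\}$ for some $\delta > 0$, or
\item[(B)] $p > d^{Cd^3}\Delta^{25}$,
\end{enumerate}
then $\lambda^{12} = 1$, or $\lambda^{12} = \chi_p^{12}$, or $\lambda$ is of Momose Type 3.
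\end{theorem}

Larson and Vaintrob \cite{LV} extended Momose's classification to abelian varieties, again with an exponential bound. For isogenies of prime degree we obtain a polynomial bound in every dimension, although the exponent now depends on the degree and the dimension.

\begin{theorem}\label{thm:abvar}
For $g \geq 1$ there are effectively computable positive integers $c = c(g)$ and $C(d,g)$ with the following property. Let $A/k$ be an abelian variety of dimension $g$, and let $\lambda$ be the character of a $k$-rational subgroup of $A$ of prime order $p > \Delta^{C(d,g)}$. Then $\lambda^c$ is the reduction, modulo a prime above $p$, of an algebraic Hecke character of $k$ of trivial conductor, whose values lie in $\Q$ or in a CM field of degree at most $2g$.
\end{theorem}

For elliptic curves without complex multiplication one expects a bound depending on $d$ alone \cite[Question 1.1]{BD2}. We do not prove this, and we say nothing about non-CM curves of Type 3. Such a bound is proved for many signatures in \cite{BD2}, and Turcas \cite{Turcas} deduces an ineffective one from the Bombieri--Lang conjecture. According to \cite[\S1.4]{Turcas}, Alp\"oge has announced that conjecture together with an explicit bound of the shape $O(d^4)$, in an archive which omits the proofs. That bound would supersede Theorem~\ref{thm:main} for non-CM curves. It does not cover Theorem~\ref{thm:abvar}, nor Theorem~\ref{thm:local}, where a bound depending on $d$ alone is false (Example~\ref{ex:no_uniform}).

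Our method never takes a generator of a power of an ideal. Once $X$ is slightly larger than $\Delta^{1/2}$, many prime ideals of norm about $X$ correspond to short vectors in a single ideal lattice. On these vectors the trace of a fixed power of Frobenius is a small integer, and modulo $p$ it is a polynomial in the coordinates. We lift this polynomial to characteristic zero, and its shape then forces the Frobenius fields to lie in $k$. The averaging over lattices is Hecke's unfolding on the Arakelov class group (see \cite{Schoof}). The lifting is in the spirit of the determinant method of Bombieri and Pila \cite{BP} and of its variants modulo $p$ \cite{CGOS}. We also use the divided differences from D\"orge's proof of Hilbert's irreducibility theorem \cite{Dorge}.

Section~\ref{sec:prelim} fixes notation and records the facts that we quote. Section~\ref{sec:types} reduces Theorems~\ref{thm:main} and~\ref{thm:local} to a statement about Frobenius fields. The lattices are introduced in Section~\ref{sec:lattices}, and that statement is proved under (B) in Section~\ref{sec:B} and under (A) in Section~\ref{sec:A}. Abelian varieties are treated in Section~\ref{sec:abvar}.

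\section{Notation and Preliminaries}\label{sec:prelim}

All number fields are taken inside $\Qbar \subset \CC$. The following notation is in force throughout.
\begin{align*}
K &: \text{the Galois closure of $k$ over $\Q$}\\
\Sigma &: \text{the set of the $d$ embeddings of $k$ in $K$}\\
G_k,\ \Cl_k,\ \fd &: \text{the absolute Galois group, class group and different of $k$}\\
p &: \text{the prime to be bounded, with $p \geq 5$}\\
\cL &: \log p\\
\fP &: \text{a fixed prime of $\Qbar$ above $p$, with residue field $\Fbar$}\\
X &: \text{a real parameter}\\
\cP &: \text{the primes of $k$ whose norm is a rational prime in $(X,2X]$.}
\end{align*}
For $\eps = \sum_{\sigma \in \Sigma} a_\sigma\sigma$ we write $\alpha^\eps = \prod_\sigma \sigma(\alpha)^{a_\sigma}$, and similarly for ideals. We regard characters of $G_k$ as functions on ideals via the Artin map, and we fix an embedding $\F_p^\times \hookrightarrow \CC^\times$. All implied constants are effective.

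\subsection{Locally elliptic characters}

\begin{definition}\label{def:loc_ell}
A character $\lambda : G_k \to \F_p^\times$ is \textbf{locally elliptic} if $\mu := \lambda^{12}$ is unramified outside $p$ and the following hold.
\begin{enumerate}
\item There is a \textbf{signature} $\eps = \sum a_\sigma\sigma$, with all $a_\sigma \in \{0,4,6,8,12\}$, such that $\mu((\alpha)) \equiv \alpha^\eps \pmod{\fP}$ for all $\alpha \in k^\times$ prime to $p$.
\item For each prime $\fq \nmid p$, either $\mu(\fq) \in \{1, \Nm(\fq)^{12}\}$, or there are $\lambda_\fq \in \F_p^\times$ and $t_\fq \in \Z$ with
\[ \lambda_\fq^{12} = \mu(\fq), \qquad \lambda_\fq^2 - t_\fq\lambda_\fq + \Nm(\fq) = 0, \qquad t_\fq^2 \leq 4\Nm(\fq). \]
\end{enumerate}
The signature is \textbf{mixed} if some $a_\sigma$ equals $6$ and another equals $4$ or $8$.
\end{definition}

The following facts are due to Momose and David. For general $k$ they are in \cite[Propositions 3.1 and 3.4, the discussion after Corollary 3.5, and \S3.2]{BD1}.

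\begin{proposition}\label{prop:isog_is_loc_ell}
The character of a $k$-rational $p$-isogeny of an elliptic curve $E/k$ is locally elliptic. Its signature is not mixed if $p \not\equiv 11 \pmod{12}$, or if $E$ is semistable at the primes above $p$.
\end{proposition}

\begin{definition}
The character $\lambda$ is of \textbf{Momose Type 3} if $k$ contains an imaginary quadratic field $L$ and its Hilbert class field, $p$ splits in $L$, and for some prime $\fp \mid p$ of $L$ we have $\mu(\fq) \equiv \alpha^{12} \pmod{\fp}$ whenever $\fq \nmid p$ and $\Nm_{k/L}(\fq) = (\alpha)$.
\end{definition}

Suppose that $4 < X < p/8$, and let $\fq \in \cP$ have norm $q$. We call $\fq$ \textbf{cuspidal} if $\mu(\fq) \in \{1,q^{12}\}$. Otherwise we fix $\lambda_\fq$ and $t_\fq$, and call $\fq$ \textbf{supersingular} if $t_\fq = 0$ and \textbf{ordinary} if $t_\fq \neq 0$. For ordinary $\fq$, let $\beta_\fq$ be a root of $T^2 - t_\fq T + q$. The imaginary quadratic field $\Q(\beta_\fq)$ is the \textbf{Frobenius field} of $\fq$. Since $q \nmid t_\fq$, the elements $\beta_\fq$ and $\bar\beta_\fq$ generate distinct primes above $q$. In particular $\beta_\fq^{12}$ is not real.

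\begin{example}\label{ex:no_uniform}
Let $p \equiv 3 \pmod 4$, and let $k$ be a quadratic field in which all primes below $p^2$ are inert. Then $\lambda = \chi_p^{(p+1)/4}$ has $\mu = \chi_p^6$, and it is locally elliptic. Indeed, above a prime $q < p^2$ we may take $\lambda_\fq = q$ and $t_\fq = 2q$, and at the remaining primes the permitted values of $t_\fq$ cover all residues modulo $p$. The bound in Theorem~\ref{thm:local} must therefore depend on $k$, even for $d = 2$.
\end{example}

\subsection{Distribution of primes}

\begin{theorem}[\cite{Axiom, Liu}]\label{thm:QRH}
The $L$-function of a finite order Hecke character of any number field has no zero with $\operatorname{Re}(s) > 31/32$.
\end{theorem}

We use this only through the next lemma, for which any fixed half-plane would do.

\begin{lemma}\label{lem:cheb}
Let $\eta > 0$. Suppose that $\Delta < p$, $d \leq \cL$ and $p^\eta \leq X \leq p^{2/3}$, and that $p$ is large in terms of $\eta$. Then $|\cP| \geq X/(2\cL)$. Moreover, a character of order $m$ of the narrow ray class group of $k$ modulo $p$ takes each of its values on a proportion of $\cP$ which is within $\cL^{-2}$ of $1/m$.
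\end{lemma}

\begin{proof}
Let $\psi$ be a character of this group. Its $L$-function has degree $d$ and conductor at most $\Delta p^d$, and $\log(\Delta p^dX^d) \ll \cL^2$. The explicit formula \cite[Chapter 5]{IK}, Theorem~\ref{thm:QRH} and partial summation give
\[ \sum_{\fq \in \cP}\psi(\fq) = \mathbf{1}_{\psi = 1}\int_X^{2X}\frac{dt}{\log t} + O(X^{31/32}\cL^3) \]
with an absolute constant. The error term absorbs the prime powers and the primes of higher degree. Now apply this to the powers of the given character and use orthogonality.
\end{proof}

\section{From Frobenius fields to Momose Types}\label{sec:types}

Until Section~\ref{sec:abvar}, $\lambda$ is a locally elliptic character satisfying (A) or (B). We choose $X$ as follows.
\begin{itemize}
\item Under (A) we put $Z = p^\eta$ and $X = \Delta^{1/2}Z^{2d}$. Here $\eta > 0$ is small in terms of $d$ and $\delta$, and $p_0(d,\delta)$ is then taken large in terms of $d$, $\delta$ and $\eta$.
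\item Under (B) we put $X = p^{1/49}$, and take $C$ large.
\end{itemize}
In both cases Lemma~\ref{lem:cheb} applies. Also $p > \Delta$, so $p$ is unramified in $K$. The following statement will be proved in Sections~\ref{sec:B} and~\ref{sec:A}.

\begin{proposition}\label{prop:key}
Every set $\cS \subseteq \cP$ of ordinary primes with $|\cS| \geq |\cP|/10$ contains a prime whose Frobenius field lies in $k$.
\end{proposition}

To apply it we compare $\mu$ with a short list of characters. Let $L \subseteq k$ be an imaginary quadratic field in which $p$ splits, and let $\fp \mid p$ be a prime of $L$. The rule $(\alpha) \mapsto \alpha^{12} \bmod \fp$ is well defined on the principal ideals of $L$ prime to $\fp$. Extend it to a $\CC^\times$-valued character of all ideals prime to $\fp$, and let $\theta_{L,\fp}$ be the composite with $\Nm_{k/L}$. The \textbf{model characters} are $1$, $\chi_p^6$, $\chi_p^{12}$ and the $\theta_{L,\fp}$. There are at most $2d+3$ of them. Like $\mu$, they are ray class characters modulo $p$.

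\begin{lemma}\label{lem:models}
The quotient of two different model characters has order at least $(p-1)/12$.
\end{lemma}

\begin{proof}
On principal ideals a model character has the form
\[ (\alpha) \longmapsto \prod_{v \mid p}\Nm_{\F_v/\F_p}(\alpha \bmod v)^{a_v}, \]
where $v$ runs over primes of $k$. For the first three characters $a_v$ is constant, equal to $0$, $6$ or $12$. For $\theta_{L,\fp}$ it is $12$ above $\fp$ and $0$ above $\bar\fp$. These exponent vectors are all distinct. For two different fields $L$ and $L'$ this holds because $p$ splits completely in $LL'$. So two of the vectors differ by $\pm 6$ or $\pm 12$ at some $v$. Take $\alpha$ to be a generator of $\F_v^\times$ at $v$, and $1$ at the other primes above $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}, given Proposition~\ref{prop:key}]
We attach to most primes $\fq \in \cP$ a model character $\theta$ with $\mu(\fq) = \theta(\fq)$. Write $q = \Nm(\fq)$. If $\fq$ is cuspidal we attach $1$ or $\chi_p^{12}$. If $\fq$ is supersingular then $\lambda_\fq^2 = -q$, and we attach $\chi_p^6$.

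Suppose that $\fq$ is ordinary with Frobenius field $L \subseteq k$. The integer $t_\fq^2 - 4q$ is a square modulo $p$, and $0 < 4q - t_\fq^2 < p$, so $p$ splits in $L$. The ideal $\Nm_{k/L}(\fq)$ has norm $q$, so after conjugating $\beta_\fq$ if necessary it equals $(\beta_\fq)$. One of the two primes $\fp \mid p$ of $L$ satisfies $\beta_\fq \equiv \lambda_\fq \pmod \fp$, and we attach $\theta_{L,\fp}$.

By Proposition~\ref{prop:key}, at least $9/10$ of $\cP$ has now received a character. By Lemma~\ref{lem:models}, there is a model character $\theta_0$ such that $\mu/\theta$ has order at least $\sqrt{(p-1)/12}$ for every other model character $\theta$. By Lemma~\ref{lem:cheb}, these other characters are attached to a proportion at most
\[ (2d+3)\left(\sqrt{12/(p-1)} + \cL^{-2}\right) \leq 1/10 \]
of $\cP$. Hence $\theta_0$ is attached to at least $4/5$ of $\cP$. Lemma~\ref{lem:cheb} also shows that a ray class character modulo $p$ which is constant on $4/5$ of $\cP$ is trivial. Thus $\mu = \theta_0$.

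We exclude $\theta_0 = \chi_p^6$ by the argument of Mazur and Momose. In this case $p \equiv 3 \pmod 4$, because $\chi_p$ is surjective and $\chi_p^6 = \lambda^{12}$. Moreover $4/5$ of the primes in $\cP$ are supersingular, and for these $-q$ is a square modulo $p$. So the character $\fq \mapsto \left(\frac{\Nm \fq}{p}\right)$ equals $-1$ on $4/5$ of $\cP$, which is impossible.

If $\theta_0 = \theta_{L,\fp}$, then $\Nm_{k/L}(\fq)$ is principal for $4/5$ of $\cP$. Hence every character of $\Cl_L$ becomes trivial when composed with $\Nm_{k/L}$. By class field theory $k$ contains the Hilbert class field of $L$, and the equality $\mu = \theta_{L,\fp}$ says that $\lambda$ is of Momose Type 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:isog_is_loc_ell} and Theorem~\ref{thm:local} we may assume that $\lambda^{12} = 1$ or $(\chi_p/\lambda)^{12} = 1$. Then $E$ or the isogenous curve has a point of order $p$ over a number field of degree at most $12d$. Merel's theorem \cite{Merel}, with Oesterl\'e's bound \cite[\S6]{DKSS}, gives $p \leq (3^{6d}+1)^2$. This is absorbed by increasing $p_0(d,\delta)$ and $C$.
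\end{proof}

\section{Prime ideals as lattice points}\label{sec:lattices}

We view $k_\R = k \otimes \R$ inside $\CC^\Sigma$, and write $\|v\| = \max_\sigma |v_\sigma|$ and $\Nm(v) = \prod_\sigma v_\sigma$. Choose integral ideals $\fa$, prime to $p$, which represent $\Cl_k$. Put
\[ \cY = \bigsqcup_{\fa}\left\{\xi \in k_\R^\times : |\Nm(\xi)|\Nm(\fa) = 1\right\}/\O_k^\times. \]
A point of $\cY$ gives a lattice $\Lambda = \xi\fa$ in $k_\R$. To a nonzero vector $v = \xi\alpha$ of $\Lambda$ we attach the integral ideal $\fb(v) = \alpha\fa^{-1}$, whose norm is $|\Nm(v)|$. In particular $\|v\| \geq 1$. By Minkowski's theorem, every $\Lambda$ has a nonzero vector with $\|v\|^d \leq \Delta^{1/2}$.

Let $r \leq d-1$ be the unit rank of $k$. In the group $\{u \in k_\R^\times : |\Nm(u)| = 1\}$, the logarithmic image of the set $\|u\|^d \leq y$ is a fixed $r$-dimensional simplex dilated by $\log y$. We normalise the Haar measure so that this set has measure $(\log y)^r$ for $y \geq 1$. This induces a measure on $\cY$. For $T \geq 1$ and $\cS \subseteq \cP$ we put
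\begin{align*}
V_T(\Lambda) &= \{v \in \Lambda \setminus \{0\} : \|v\|^d \leq T\},\\
V_\cS(\Lambda) &= \{v \in V_{6X}(\Lambda) : \fb(v) \in \cS\}.
\end{align*}

\begin{lemma}\label{lem:unfold}
For $1 \leq T \leq p/3$ and $\cS \subseteq \cP$ we have
\[ \int_\cY |V_T(\Lambda)|\,d\Lambda \leq T\cL^{2d}, \qquad \int_\cY |V_\cS(\Lambda)|\,d\Lambda \geq |\cS|. \]
In particular $\cY$ has measure at most $\Delta^{1/2}\cL^{2d}$.
\end{lemma}

\begin{proof}
Fix a nonzero integral ideal $\fb$. Exactly one representative $\fa$ makes $\fa\fb$ principal, say $\fa\fb = (\alpha)$. The vectors with $\fb(v) = \fb$ are the $\xi u\alpha$ with $u \in \O_k^\times$. Unfolding the sum over $u$ gives
\[ \int_\cY \#\{v \in V_T(\Lambda) : \fb(v) = \fb\}\,d\Lambda = \left(\log \frac{T}{\Nm(\fb)}\right)^r \]
if $\Nm(\fb) \leq T$, and $0$ otherwise. By comparison with the $d$-fold divisor function, there are at most $T(1+\log T)^{d-1}$ ideals of norm at most $T$. This proves the first inequality. The second holds because $\log(6X/\Nm(\fq)) \geq 1$ for $\fq \in \cP$. For the last assertion take $T = \Delta^{1/2}$.
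\end{proof}

Note that the set $\cS$ of Proposition~\ref{prop:key} satisfies $|\cS| \geq X\cL^{-2}$, by Lemma~\ref{lem:cheb}.

\section{A bound which is uniform in the degree}\label{sec:B}

In this section we prove Proposition~\ref{prop:key} under (B), and implied constants are absolute. Since $\cL \geq Cd^3\log d$, a factor $\cL^{O(d^3)}$ is smaller than any prescribed positive power of $p$ once $C$ is large.

\subsection{A line containing many primes}

Let $V$ be the set of all $v \in \Lambda$ with $\|v\|^d \leq 2^d \cdot 6X$. By Lemma~\ref{lem:unfold} we may choose $\Lambda = \xi\fa$ so that $|V_\cS(\Lambda)| \geq \cL^{-4d}|V|$. Let $w$ be a shortest nonzero vector of $\Lambda$, and put $W = \lceil \cL^{5d} \rceil$. Since $\Delta^{1/2} < p^{1/50}$, we have $(W\|w\|)^d \leq 6X$. Hence $v - nw \in V$ whenever $v \in V_\cS(\Lambda)$ and $0 \leq n < W$. By the pigeonhole principle there is $v_0 \in V$ such that $v_0 + nw \in V_\cS(\Lambda)$ for at least $\cL^d$ integers $n \in [0,W)$. Let $\cN$ consist of $12d+1$ of these integers.

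Write $v_0 + nw = \xi\alpha(n)$, where $\alpha(n) = \alpha_0 + n\omega$ with $\alpha_0, \omega \in \fa$. The polynomial
\[ Q(n) = \Nm(\alpha(n))/\Nm(\fa) \in \Z[n] \]
has degree $d$, and its coefficients are at most $3^d \cdot 6X$ in absolute value. For $n \in \cN$, the prime $\fq_n = \alpha(n)\fa^{-1}$ lies in $\cS$ and has norm $q_n = |Q(n)|$. Write $\beta_n = \beta_{\fq_n}$. Define $U, U' \in \Fbar[n]$ by
\[ U = \mu(\fa)^{-1}\prod_\sigma \sigma(\alpha(n))^{a_\sigma}, \qquad U' = \mu(\fa)\Nm(\fa)^{-12}\prod_\sigma \sigma(\alpha(n))^{12-a_\sigma}. \]
They have degree at most $12d$, and $UU' = Q^{12}$. For $n \in \cN$ we have $\mu(\fq_n) = U(n)$, and so
\[ \beta_n^{12} + \bar\beta_n^{12} \equiv U(n) + U'(n) \pmod{\fP}. \]

Let $M$ be the Vandermonde determinant of $\cN$. It is prime to $p$, and $|M| \leq \cL^{O(d^3)}$. Lagrange interpolation gives $F \in \Z[n]$ of degree at most $12d$, with coefficients at most $X^6\cL^{O(d^3)}$, such that $F(n) = M(\beta_n^{12} + \bar\beta_n^{12})$ on $\cN$. Since $|\cN| > 12d$, we have $F \equiv M(U+U')$ as polynomials. Therefore
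\begin{equation}\label{eqn:G}
G := F^2 - 4M^2Q^{12} \equiv M^2(U-U')^2 \pmod{\fP}.
\end{equation}
For $n \in \cN$ we have $G(n) = M^2(\beta_n^{12} - \bar\beta_n^{12})^2 < 0$.

\subsection{Lifting the square}

Write $G = S^2R$ with $S, R \in \Z[n]$, where $R$ has no repeated complex root, and let $\rho = \deg R$. By Mignotte's bound, the coefficients of $S$ and $R$ are at most $2^{24d}\|G\|_2 \leq X^{12}\cL^{O(d^3)} < p$. So reduction modulo $p$ preserves their degrees. By \eqref{eqn:G}, $R$ reduces to $R_1^2$ for some $R_1 \in \Fbar[n]$ of degree $\rho/2$.

Suppose that $\rho > 0$. Modulo $p$, both $R$ and its derivative are divisible by $R_1$. Their Sylvester matrix, which has size $2\rho-1$ and nonzero determinant, thus has corank at least $\rho/2$ modulo $p$. Hence $p^{\rho/2}$ divides the determinant, and Hadamard's inequality gives
\[ p^{\rho/2} \leq \left(X^{12}\cL^{O(d^3)}\right)^{2\rho}. \]
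This says that $p \leq p^{48/49}\cL^{O(d^3)}$, which is false.

So $R$ is a negative constant, and $L = \Q(\sqrt R)$ is the Frobenius field of $\fq_n$ for every $n \in \cN$. The polynomial $P = (F + S\sqrt R)/(2M) \in L[n]$ satisfies $P\bar P = Q^{12}$, and $P(n) \in \{\beta_n^{12}, \bar\beta_n^{12}\}$ for $n \in \cN$.

Up to a constant, $Q$ is a power of the minimal polynomial $f$ of $-\alpha_0/\omega \in k$. If $f$ were irreducible over $L$, then $P = zQ^6$ for some $z \in L^\times$, and so $(\beta_n/\bar\beta_n)^6 \in \{z, \bar z\}$ for all $n \in \cN$. The ideal generated by $\beta_n/\bar\beta_n$ is nontrivial and supported above $q_n$. All the $q_n$ would therefore be equal, whereas $|Q|$ takes each value at most $2d$ times. Hence $f$ is reducible over $L$, which means that $L \subseteq \Q(\alpha_0/\omega) \subseteq k$. This proves Proposition~\ref{prop:key} under (B). \qed

\section{The exponents \texorpdfstring{$1$ and $3/2$}{1 and 3/2}}\label{sec:A}

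We now prove Proposition~\ref{prop:key} under (A), using the whole lattice. Recall that $Z = p^\eta$ and $X = \Delta^{1/2}Z^{2d}$. Implied constants in this section depend only on $d$. We write $Y \lesssim Y'$ if $|Y| \leq Z^{c}Y'$ for some $c$ depending only on $d$. Since $\Delta^\gamma \leq p^{1-\delta/(2+\delta)}$, we may choose $\eta$ so small that, at each of its finitely many uses below,
\begin{equation}\label{eqn:small}
Y \lesssim \Delta^\gamma \quad\text{implies}\quad |Y| < p.
\end{equation}

\subsection{A well-rounded lattice containing many primes}

Let $s_1 \leq \dots \leq s_d$ be the successive minima of $\Lambda$ with respect to $\|\cdot\|$. Then $1 \leq s_1^d \leq \Delta^{1/2}$, and $s_1 \cdots s_d \asymp \Delta^{1/2}$ by Minkowski's second theorem. There is a basis $v_1, \dots, v_d$ of $\Lambda$ with $\|v_i\| \ll s_i$. Its determinant in $\CC^\Sigma$ has absolute value $\Delta^{1/2}$, so Cramer's rule gives
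\begin{equation}\label{eqn:coords}
|x_i| \ll \|x_1v_1 + \dots + x_dv_d\|/s_i \qquad (x \in \CC^d).
\end{equation}

\begin{lemma}\label{lem:rounded}
There is a lattice $\Lambda$ with $s_1^d > \Delta^{1/2}/Z$ and $|V_\cS(\Lambda)| \gg Z^{2d}\cL^{-2d-2}$.
\end{lemma}

\begin{proof}
By \eqref{eqn:coords}, every $\Lambda$ satisfies
\[ |V_\cS(\Lambda)| \ll \prod_i \left(1 + X^{1/d}/s_i\right) \ll X/\Delta^{1/2} + (X/s_1^d)^{1-1/d}. \]
For $1 \leq T \leq \Delta^{1/2}$, the lattices with $T/2 < s_1^d \leq T$ have measure at most $T\cL^{2d}$ by Lemma~\ref{lem:unfold}. Their contribution to $\int |V_\cS(\Lambda)|\,d\Lambda$ is therefore
\[ \ll X\cL^{2d}\left(T/\Delta^{1/2} + (T/X)^{1/d}\right). \]
Summing over $T = 2^{-i}\Delta^{1/2}/Z$, we see that the lattices with $s_1^d \leq \Delta^{1/2}/Z$ contribute $O(X\cL^{2d}/Z)$, which is less than $|\cS|/2$. The other lattices contribute at least $X\cL^{-2}/2$, and their measure is at most $\Delta^{1/2}\cL^{2d}$.
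\end{proof}

Fix such a lattice $\Lambda = \xi\fa$. Its minima satisfy
\[ \Delta^{1/(2d)}Z^{-1} \leq s_i \ll \Delta^{1/(2d)}Z. \]
Let $\cA \subset \Z^d$ be the set of coordinate vectors of $V_\cS(\Lambda)$. By \eqref{eqn:coords} it lies in a box
\[ \cB = \Z^d \cap \prod_i [-\ell_i,\ell_i], \qquad Z \leq \ell_i \ll Z^3, \qquad |\cB| \ll Z^{2d}. \]
Thus $|\cA| \gg \cL^{-2d-2}|\cB|$. We will shrink $\cA$ by bounded factors without changing notation. By the Schwartz--Zippel lemma,
\begin{equation}\label{eqn:SZ}
\text{a nonzero polynomial over $\Fbar$ of degree at most $6d$ has $O(|\cB|/Z)$ zeros in $\cB$.}
\end{equation}
This number is negligible in comparison with $|\cA|$.

The elements $\omega_i = \xi^{-1}v_i$ form a basis of $\fa$. Put $y_\sigma = \sum_i \sigma(\omega_i)x_i$. Since $p \nmid \Delta\Nm(\fa)$, these $d$ linear forms are independent modulo $\fP$. For $x \in \cA$ let $\fq_x = (\sum x_i\omega_i)\fa^{-1} \in \cS$, and write $t_x$, $\lambda_x$ for $t_{\fq_x}$, $\lambda_{\fq_x}$. After shrinking $\cA$ to fix a sign, we have $\Nm(\fq_x) = Q(x)$ on $\cA$, where
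\[ Q = \kappa\prod_\sigma y_\sigma \in \Z[x], \qquad \kappa = \pm\Nm(\fa)^{-1}. \]
The coefficients of $Q$ are $\ll s_d^d \lesssim X$.

\subsection{Lifting the traces}

Let $e$ be the least positive integer for which all $b_\sigma := ea_\sigma/12$ are integers. Then $e \in \{1,2,3,6\}$, and $e = 6$ exactly when the signature is mixed. Consequently
\begin{equation}\label{eqn:e}
X^{e/2} \lesssim \Delta^{e/4} \leq \Delta^\gamma.
\end{equation}
For $x \in \cA$ we have $\lambda_x^{12} = \mu(\fa)^{-1}\prod y_\sigma(x)^{a_\sigma}$, so $\lambda_x^e\prod y_\sigma(x)^{-b_\sigma}$ takes at most $12$ values. We shrink $\cA$ so that it takes a single value $u \in \Fbar^\times$, and we define $U, U' \in \Fbar[x]$ by
\[ U = u\prod_\sigma y_\sigma^{b_\sigma}, \qquad U' = \kappa^eu^{-1}\prod_\sigma y_\sigma^{e-b_\sigma}. \]
These have degree at most $6d$, and $UU' = Q^e$. Let $D_e$ be the integer polynomial with $D_e(z+z',zz') = z^e + z'^e$. For $x \in \cA$ the integer $D_e(t_x,Q(x))$ is $\ll X^{e/2}$, and it is congruent to $U(x) + U'(x)$.

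\begin{lemma}\label{lem:lift}
There are an integer $M \lesssim 1$ prime to $p$, and $F \in \Z[x]$ of degree at most $6d$ with coefficients $\lesssim X^{e/2}$, such that
\[ F \equiv M(U+U') \pmod \fP \qquad\text{and}\qquad F(x) = MD_e(t_x,Q(x)) \text{ for all } x \in \cA. \]
\end{lemma}

\begin{proof}
Consider the matrix of values on $\cA$ of the monomials of degree at most $6d$. By \eqref{eqn:SZ}, its rank modulo $p$ is the number of monomials. Choose a maximal square submatrix whose determinant $M$ is prime to $p$. Its entries are $\lesssim 1$. Cramer's rule gives $F$ of the stated size which takes the required values at the chosen points. The polynomial $F - M(U+U')$ vanishes modulo $\fP$ at these points, and hence identically. Now for any $x \in \cA$, the integer $F(x) - MD_e(t_x,Q(x))$ is divisible by $p$ and is $\lesssim X^{e/2}$. It is zero by \eqref{eqn:small} and \eqref{eqn:e}.
\end{proof}

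\subsection{Excluding sextic, quartic and mixed signatures}

\begin{lemma}\label{lem:e1}
We have $e = 1$; that is, every $a_\sigma$ is $0$ or $12$.
\end{lemma}

\begin{proof}
The ideal $\omega_1\fa^{-1}$ has norm $\ll \Delta^{1/2}$, so $\omega_1$ is prime to $p$. For $\sigma \neq \sigma'$, the linear form $\sigma'(\omega_1)y_\sigma - \sigma(\omega_1)y_{\sigma'}$ is nonzero modulo $\fP$ and does not involve $x_1$. By \eqref{eqn:SZ}, there is a line parallel to the first axis which contains $\gg \ell_1\cL^{-2d-2}$ points of $\cA$, and on which none of these forms vanishes modulo $\fP$. We restrict everything to this line and write $n = x_1$. Modulo $\fP$, the $y_\sigma$ become polynomials of degree one in $n$ with distinct roots.

We first show that $t_n$ agrees with a polynomial at many points. By Lemma~\ref{lem:lift}, $t_n$ is a root of
\[ H(n,T) = D_e(T,Q(n)) - F(n)/M, \]
which is monic of degree $e$ in $T$. For complex $n$ with $|n| \leq 2\ell_1$, its roots are $\lesssim X^{1/2}$, and so are smaller than $p$. The discriminant with respect to $T$ of the squarefree part of $H$ has $O(1)$ complex zeros.

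Cover $[-\ell_1,\ell_1]$ by $O(\ell_1/W)$ intervals of length $W = \cL^{2d+3}$, and discard those whose centre is within $Z^{1/2}$ of one of these zeros. This discards $O(Z^{1/2})$ integers, so some remaining interval contains $\gg \cL$ points of $\cA$. On the closed disc of radius $Z^{1/2}$ about its centre, the roots of $H$ are given by at most $e$ holomorphic functions. One of them, $f$, satisfies $f(n) = t_n$ on a set $\cN$ of $\gg \cL$ integers of the interval.

Put $j = \lceil 4/\eta \rceil$. For distinct $n_0, \dots, n_j \in \cN$, integration over the boundary of the disc bounds the divided difference:
\[ \left|\sum_{i=0}^j \frac{t_{n_i}}{\prod_{h \neq i}(n_i - n_h)}\right| = \left|\frac{1}{2\pi}\oint \frac{f(z)\,dz}{\prod_h (z-n_h)}\right| \leq 2^{j+1}pZ^{-j/2} \leq \frac{2^{j+1}}{p}. \]
The sum is a rational number with denominator at most $W^{j(j+1)/2}$, so it vanishes when $p$ is large. Thus $t_n = R(n)$ on all of $\cN$, for some $R \in \Q[n]$ of degree less than $j$. The coefficients of $R$ are $p$-integral, because the points of $\cN$ are distinct modulo $p$.

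We now work over $\Fbar(n)$. The polynomial $D_e(R,Q) - U - U'$ has degree at most $6(j+d) < |\cN|$ and vanishes on $\cN$, so it is zero. Let $z, z'$ be the roots of $T^2 - RT + Q$ in an algebraic closure of $\Fbar(n)$. Then $z^e + z'^e = U + U'$ and $z^ez'^e = UU'$, so we may assume that $z^e = U$.

By the minimality of $e$, no prime factor of $e$ divides all the multiplicities $b_\sigma$ of the roots of $U$. By Kummer theory $T^e - U$ is irreducible over $\Fbar(n)$, and hence $e \leq 2$. If $e = 2$, then $T^2 - RT + Q = T^2 - U$. This gives $p \mid t_n$ for $n \in \cN$, whereas $0 < |t_n| < p$.
\end{proof}

\subsection{Finding the imaginary quadratic field}

By Lemma~\ref{lem:e1}, $\Sigma$ is the disjoint union of the sets on which $a_\sigma$ is $0$ and $12$. We name them $\Phi$ and $\Phi'$ in such a way that $|\Phi| \leq d/2$. For $\nu \in \Z_{\geq 0}^\Sigma$ write $y^\nu = \prod y_\sigma^{\nu_\sigma}$ and $|\nu| = \sum \nu_\sigma$, and identify subsets of $\Sigma$ with their indicator vectors. Lemma~\ref{lem:lift} now says that $F(x) = Mt_x$ on $\cA$, and that
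\begin{equation}\label{eqn:two_terms}
F \equiv M\left(u_1y^{\Phi} + u_2y^{\Phi'}\right) \pmod \fP, \qquad u_1u_2 = \kappa.
\end{equation}
The coefficients of $F$ are smaller than $p$, so $F$ has terms only in degrees $|\Phi|$ and $|\Phi'|$.

Suppose first that $\Phi = \emptyset$. Then $F = F_0 + F_d$, with $F_0$ constant and $F_d$ homogeneous of degree $d$. The coefficients of $F_0F_d - M^2Q$ are divisible by $p$ and are $\lesssim X$, so they vanish by \eqref{eqn:small}. This gives $M^2(t_x^2 - 4Q(x)) = (F_0 - F_d(x))^2 \geq 0$ for $x \in \cA$, which is false. Hence $\Phi \neq \emptyset$.

Expand $F = \sum_\nu c_\nu y^\nu$ with $c_\nu \in K$. Since $F$ has rational coefficients, $\tau(c_\nu) = c_{\tau\nu}$ for all $\tau \in \Gal(K/\Q)$. Let $\omega_i^*$ be the basis of $(\fa\fd)^{-1}$ which is dual to $\omega_i$ under the trace. Then $x_i = \sum_\sigma \sigma(\omega_i^*)y_\sigma$, so
\[ \fc_\nu := c_\nu\prod_\sigma \sigma(\fa\fd)^{\nu_\sigma}\O_K \]
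is an integral ideal of $K$. In particular $c_\nu$ is integral at every prime above $p$.

\begin{lemma}\label{lem:orbit}
Suppose that $c_\nu \neq 0$ and $|\nu| \leq d/2$. Then $\Nm(\fc_\nu)^{1/[K:\Q]} \lesssim \Delta^{1/2}$, and more than half of the Galois orbit of $\nu$ lies in $\{\Phi, \Phi'\}$.
\end{lemma}

\begin{proof}
The vector $\sum x_iv_i$ has coordinates $\xi_\sigma y_\sigma$. Apply \eqref{eqn:coords} with $y_\sigma = 1$ and the other forms equal to $0$. This gives $|\sigma(\omega_i^*)| \ll |\xi_\sigma|/s_1$. Therefore
\[ |c_{\nu}| \lesssim X^{1/2}s_1^{-|\nu|}\prod_\sigma |\xi_\sigma|^{\nu_\sigma}, \]
and likewise with $\tau\nu$ in place of $\nu$. We multiply these bounds over all $\tau \in \Gal(K/\Q)$. This group is transitive on $\Sigma$, and we have $\prod_\sigma|\xi_\sigma| = \Nm(\fa)^{-1}$ and $\Nm(\fd) = \Delta$. The powers of $\Nm(\fa)$ cancel, and we obtain
\[ \Nm(\fc_\nu)^{1/[K:\Q]} \lesssim X^{1/2}\left(\Delta^{1/d}/s_1\right)^{|\nu|} \lesssim \Delta^{1/4+|\nu|/(2d)} \leq \Delta^{1/2}. \]

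If $\tau\nu \notin \{\Phi,\Phi'\}$, then $\tau(c_\nu) \equiv 0 \pmod \fP$ by \eqref{eqn:two_terms}, so the prime $\tau^{-1}(\fP \cap \O_K)$ divides $\fc_\nu$. As $p$ is unramified in $K$, a prime of norm $p^f$ arises in this way from at most $f$ elements $\tau$. If this happened for at least half of all $\tau$, we would have $\Nm(\fc_\nu) \geq p^{[K:\Q]/2}$. Then $p \lesssim \Delta$, contrary to \eqref{eqn:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} under \textup{(A)}]
By \eqref{eqn:two_terms} we have $c_\Phi \neq 0$. The orbit of $\Phi$ has at least two elements, since $\Phi$ is a nonempty proper subset of $\Sigma$. By Lemma~\ref{lem:orbit} it contains $\Phi'$ and has at most three elements. Containing $\Phi'$, it is closed under complements, so its size is even. The orbit is therefore $\{\Phi,\Phi'\}$. In particular $F$ is homogeneous of degree $d/2$, and Lemma~\ref{lem:orbit} gives
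\[ F = c_\Phi y^\Phi + c_{\Phi'}y^{\Phi'}. \]
Let $L$ be the quadratic field fixed by the stabiliser of $\Phi$. The group $\Gal(K/k)$ fixes an element of $\Sigma$, so it cannot interchange $\Phi$ and $\Phi'$. Hence $L \subseteq k$.

The rational number $m = c_\Phi c_{\Phi'}\Delta/\kappa$ generates the ideal $\fc_\Phi\fc_{\Phi'}$. So it is an integer, and $m \lesssim \Delta$ by Lemma~\ref{lem:orbit}. By \eqref{eqn:two_terms} we have $m \equiv M^2\Delta \pmod p$, and \eqref{eqn:small} gives $m = M^2\Delta$. Thus $c_\Phi c_{\Phi'} = M^2\kappa$. For $x \in \cA$, the elements $c_\Phi y^\Phi(x)/M$ and $c_{\Phi'}y^{\Phi'}(x)/M$ of $L$ therefore have sum $t_x$ and product $\Nm(\fq_x)$. So $L$ is the Frobenius field of $\fq_x$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:local}.

\section{Abelian varieties of any dimension}\label{sec:abvar}

When the exponent is allowed to depend on the degree, two primes in one lattice are enough. Let $A$ and $\lambda$ be as in Theorem~\ref{thm:abvar}, so that $p$ is unramified in $k$. We use the following consequences of the theorems of Grothendieck \cite[Expos\'e IX]{SGA7} and Raynaud \cite{Raynaud}; see \cite[\S4]{LV}. There is an even integer $c_0$, depending only on $g$, such that $\mu := \lambda^{c_0}$ is unramified outside $p$ and has the following properties.
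\begin{enumerate}
\item There is $\eps = \sum a_\sigma\sigma$, with integers $0 \leq a_\sigma \leq c_0$, such that $\mu((\alpha)) \equiv \alpha^\eps \pmod \fP$ for all $\alpha$ prime to $p$.
\item For each prime $\fq \nmid p$ we have $\mu(\fq) \equiv \beta_\fq^{c_0} \pmod \fP$, where $\beta_\fq$ is an algebraic integer of degree at most $2g$. All its conjugates have absolute value $\Nm(\fq)^{w/2}$, for some $w \in \{0,1,2\}$ depending on $\fq$.
\end{enumerate}
One may take $c_0 = |\mathrm{GL}_{2g}(\Z/12\Z)|$, because $A$ is semistable over $k(A[12])$.

\begin{proof}[Proof of Theorem~\ref{thm:abvar}]
Implied constants depend on $d$ and $g$. Put $X = p^\eta$, with $\eta$ small in terms of $d$ and $g$. Since $\Delta \geq 3$, taking $C(d,g)$ large ensures that $X > \Delta$ and that $p$ is as large as we need. Call $\fq \in \cP$ \textbf{good} if $\fq^\eps = (\beta_\fq^{c_0})$ as ideals of $K(\beta_\fq)$, and let $\cS$ be the set of the other primes in $\cP$.

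We claim that, for each $\Lambda$, the primes $\fb(v)$ with $v \in V_\cS(\Lambda)$ all have the same norm. Let $v, v' \in V_\cS(\Lambda)$ give primes $\fq, \fq'$ of norms $q, q'$. Then $\alpha = v/v' \in k$ generates $\fq/\fq'$. Since $\|v\|^d, \|v'\|^d \leq 6X$ and $|\Nm(v')| > X$, its conjugates have absolute value at most $6$. The algebraic integer
\[ q'^{\,c_0d}\left(\alpha^\eps\beta_{\fq'}^{c_0} - \beta_\fq^{c_0}\right) \]
lies in $\fP$, has degree at most $4g^2d!$, and has conjugates of size at most $X^{O(1)}$. For small $\eta$ its norm is less than $p$, so it is zero. If $q \neq q'$, comparing the ideal factors above $q$ shows that $\fq$ is good, a contradiction. This proves the claim.

At most $d$ primes have a given norm, and $k$ has $O(1)$ units whose conjugates are all at most $6$ in absolute value. Hence $|V_\cS(\Lambda)| \ll 1$. Lemma~\ref{lem:unfold} gives $|\cS| \ll \Delta^{1/2}\cL^{2d}$, so at least $9/10$ of $\cP$ is good. By Lemma~\ref{lem:cheb}, the good primes generate $\Cl_k$.

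Let $L \subseteq K$ be the field fixed by the stabiliser of $\eps$, so that $\alpha^\eps \in L$ for all $\alpha \in k^\times$. Take a good prime $\fq$, of norm $q$. The ideals $\sigma(\fq)\O_K$ are pairwise coprime, because their product is the squarefree ideal $q\O_K$. An automorphism fixing $\beta_\fq$ therefore fixes $\eps$, so $L \subseteq \Q(\beta_\fq)$. Similarly, the relation $\beta_\fq\rho(\beta_\fq) = q^w$ gives
\begin{equation}\label{eqn:balanced}
\eps + \rho\eps = c_0w\sum_\sigma\sigma
\end{equation}
for every complex conjugation $\rho \in \Gal(\Qbar/\Q)$. Thus $L$ has degree at most $2g$, and it is a CM field or totally real. In the latter case \eqref{eqn:balanced} shows that $\eps$ is constant, and $L = \Q$.

Let $N$ be the least common multiple of the orders of the roots of unity of degree at most $4g^2$. By \eqref{eqn:balanced}, all conjugates of $\alpha^\eps$ have the same absolute value. If $\alpha$ is a unit, then $\alpha^{N\eps} = 1$ by Kronecker's theorem. Hence $(\alpha) \mapsto \alpha^{N\eps}$ is well defined, and it extends to a $\Qbar^\times$-valued homomorphism $\Psi$ on all fractional ideals of $k$. This is an algebraic Hecke character of trivial conductor. Modulo $\fP$ it differs from $\mu^N$ by a character of $\Cl_k$. After multiplying $\Psi$ by the Teichm\"uller lift of that character, we have $\Psi \equiv \mu^N \pmod \fP$.

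It remains to show that $\Psi$ takes values in $L$, and it suffices to check this at a good prime $\fq$. Let $h = |\Cl_k|$ and $\fq^h = (\pi)$. The unit $\pi^\eps/\beta_\fq^{c_0h}$ lies in $\Q(\beta_\fq)$ and its conjugates all have the same absolute value, so its $N$th power is $1$. Thus $\Psi(\fq)/\beta_\fq^{c_0N}$ is an $h$th root of unity which is congruent to $1$ modulo $\fP$. Since $h \leq \Delta^{1/2}\cL^{d} < p$ by Minkowski's theorem, we get $\Psi(\fq) = \beta_\fq^{c_0N}$.

Finally, if $\tau$ fixes $L$, then it fixes the ideal $\fq^\eps = (\beta_\fq^{c_0})$. So $\tau(\beta_\fq)/\beta_\fq$ is a unit of degree at most $4g^2$ whose conjugates have absolute value $1$. It follows that $\beta_\fq^N \in L$, and the theorem holds with $c = c_0N$.
\end{proof}

\begin{thebibliography}{CGOS12}

\bibitem[Axi26]{Axiom} Axiom Math, \emph{A quasi-Riemann hypothesis for Dedekind zeta functions}, preprint (2026), hexagon:2610.00200v2.

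\bibitem[BD22]{BD1} B.~S. Banwait and M.~Derickx, \emph{Explicit isogenies of prime degree over number fields}, arXiv:2203.06009.

\bibitem[BD23]{BD2} B.~S. Banwait and M.~Derickx, \emph{Towards strong uniformity for isogenies of prime degree}, arXiv:2302.08350.

\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[CGOS12]{CGOS} J.~Cilleruelo, M.~Z. Garaev, A.~Ostafe and I.~E. Shparlinski, \emph{On the concentration of points of polynomial maps and applications}, Math. Z. \textbf{272} (2012), 825--837.

\bibitem[Dav11]{David} A.~David, \emph{Caract\`ere d'isog\'enie et crit\`eres d'irr\'eductibilit\'e}, arXiv:1103.3892.

\bibitem[DKSS23]{DKSS} M.~Derickx, S.~Kamienny, W.~Stein and M.~Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory \textbf{17} (2023), 267--308.

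\bibitem[D\"or27]{Dorge} K.~D\"orge, \emph{Einfacher Beweis des Hilbertschen Irreduzibilit\"atssatzes}, Math. Ann. \textbf{96} (1927), 176--182.

\bibitem[Gro72]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[LV14]{LV} E.~Larson and D.~Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu \textbf{13} (2014), 517--559.

\bibitem[Liu26]{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[Maz78]{Mazur} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

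\bibitem[Mer96]{Merel} L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem[Mom95]{Momose} F.~Momose, \emph{Isogenies of prime degree over number fields}, Compositio Math. \textbf{97} (1995), 329--348.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re} s > 7/8$}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem[Ray74]{Raynaud} M.~Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France \textbf{102} (1974), 241--280.

\bibitem[Sch08]{Schoof} R.~Schoof, \emph{Computing Arakelov class groups}, in Algorithmic number theory, MSRI Publ. \textbf{44}, Cambridge Univ. Press, 2008, 447--495.

\bibitem[Tur26]{Turcas} G.~C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

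\end{thebibliography}

\end{document}
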